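\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\var}{\operatorname{var}}
\newcommand{\wto}{\xrightarrow[n\to\infty]{\rm(d)}}

\begin{document}

\title[Directed random graphs in thin rectangles]
{The Tracy-Widom limit for longest paths in a directed random graph
for every exponent below one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Join each pair of comparable vertices of $\Z^2$ by a directed edge with
probability $p$, and let $L_{n,m}$ be the length of a longest path in an
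$n\times m$ rectangle. Konstantopoulos and Trinajsti\'c proved that
$L_{n,[n^a]}$ has Tracy-Widom fluctuations when $a<3/14$. We prove this for
every $a<1$. Their explicit centering is valid for $a<3/7$; for larger $a$ we
add a deterministic correction. The proof also applies to last passage
percolation with i.i.d.\ weights having an exponential moment, where the known
range was $a<3/7$.
\end{abstract}

\maketitle

\section{Introduction}

The directed random graph of Barak and Erd\H{o}s \cite{BE} has vertex set $\Z$
and contains each edge $i\to j$, $i<j$, with probability $p\in(0,1)$,
independently. Its longest paths have been studied in connection with parallel
computation and food chains; see the survey \cite{FKMR}. Their length grows
linearly, at a rate $C=C(p)$ investigated in \cite{FK}.

The same rule defines a graph on $\Z\times\Z$ with the componentwise order. Let
$L_{n,m}$ be the maximum length of a path in $[0,n]\times[1,m]$. For fixed $m$,
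Denisov, Foss and Konstantopoulos \cite{DFK} showed that
$(L_{n,m}-Cn)/(\sigma\sqrt n)$ converges, for a suitable $\sigma>0$, to a
Brownian directed percolation time. By \cite{Bar}, this has the law of the
largest eigenvalue $\lambda_m$ of an $m\times m$ GUE matrix, and
$m^{1/6}(\lambda_m-2\sqrt m)$ converges to the Tracy-Widom law $F_{\rm TW}$
\cite{TW}. Konstantopoulos and Trinajsti\'c \cite{KT} took both limits at once
and proved that
\begin{equation}\label{old}
n^{a/6}\bigg(\frac{L_{n,[n^a]}-Cn}{\sigma\sqrt n}-2\sqrt{n^a}\bigg)\wto F_{\rm TW}
\end{equation}
for $0<a<3/14$.

For last passage percolation with i.i.d.\ weights, the analogue of \eqref{old}
is due to Baik and Suidan \cite{BS} and to Bodineau and Martin \cite{BM}. The
latter reach $a<3/7$ when all moments are finite, and McKeown and Zhang
\cite{MZ} obtain the directed landscape in the same range. These proofs couple
each line with a Brownian motion. The errors add up to at least order $m$, while
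the fluctuations have order $n^{1/2}m^{-1/6}$, and the two meet at $a=3/7$. We
know of no result beyond this exponent for general weights.

We prove the Tracy-Widom limit for all $a<1$, in both models. The coupling is
used only to start an induction on the number of lines. Suppose that a layer of
$r$ lines is within $sr^{1/3}$ of a Brownian layer in distribution, whatever
the boundary data. Exchanging $K$ such layers one by one costs $Ksr^{1/3}$,
which is too much by a factor $K^{2/3}$. We show that the effect of one layer
is governed by two numbers, and that both can be cancelled by subtracting a
linear function from the path lengths. After this, the layer in position $t$
from the nearer end contributes only about $t^{-2/3}sr^{1/3}$. These terms sum
to $s(Kr)^{1/3}$, so the relative error hardly grows.

Several of our tools have precedents. The initial coupling follows
\cite{BM,KT}. Lindeberg's method was applied to thin rectangles by Suidan
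\cite{Sui}, and an exchange of time strips underlies the characterization of
the directed landscape by Dauvergne and Zhang \cite{DZ}. Section~\ref{SP} uses
a bisection argument as in \cite{BSS} and a bootstrap of tail bounds in the
spirit of \cite{GH}. The appendix rests on the Brownian Gibbs property
\cite{CH}, on the isometry of Dauvergne, Ortmann and Vir\'ag \cite{DOV}, and on
the way Sarkar and Vir\'ag \cite{SV} reduce general initial data to a few
lines.

Rectangles with $m$ proportional to $n$ are not covered. Vertex weights are
treated in the last section.

\section{The one-dimensional graph and Brownian directed percolation}

In the graph on $\Z$, let $L[x,y]$ be the maximum length of a path in $[x,y]$.
A \emph{skeleton point} is a vertex joined by a path to every other vertex. Let
$\Gamma_1<\Gamma_2<\cdots$ be the positive ones. We use the following facts
from \cite{DFK} and \cite[Section 2]{KT}. The skeleton is a stationary renewal
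process whose gaps have an exponential moment. The pieces of the graph between
$\Gamma_k$ and $\Gamma_{k+1}$, $k\ge1$, are i.i.d. Finally,
$L[x,y]=L[x,\Gamma_k]+L[\Gamma_k,y]$ whenever $x\le\Gamma_k\le y$. The
constants in \eqref{old} are
\[
C=\frac{EL[\Gamma_1,\Gamma_2]}{E(\Gamma_2-\Gamma_1)},\qquad
\sigma^2=\frac{\var\big(L[\Gamma_1,\Gamma_2]-C(\Gamma_2-\Gamma_1)\big)}
{E(\Gamma_2-\Gamma_1)}>0 .
\]
Thus $u\mapsto L[\Gamma_1,\Gamma_1+[u]]$ is a cumulative process with
exponential moments. By Bashtova and Shashkin \cite[Theorem 1]{BaSh}, it can be
coupled with a standard Brownian motion $B$ so that, for $t\ge1$ and $v>0$,
\begin{equation}\label{kmt}
P\Big(\sup_{u\le t}\big|L[\Gamma_1,\Gamma_1+[u]]-Cu-\sigma B_u\big|>c\log t+v\Big)
\le ce^{-v/c}.
\end{equation}
Here and below, $c$ is a large constant which may change from line to line.

A \emph{layer} is an interval $I=(t,t+r]$ of $|I|=r$ lines. Given independent
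standard Brownian motions $B^{(j)}$, put
\[
B_I(x,x')=\sup_{x=x_t\le\dots\le x_{t+r}=x'}\
\sum_{j\in I}\big[B^{(j)}_{x_j}-B^{(j)}_{x_{j-1}}\big].
\]
This has the law of $\sqrt{x'-x}\,\lambda_r$. By \cite{LR} and Gaussian
concentration,
\begin{equation}\label{LR}
P(|\lambda_r-2\sqrt r|>vr^{-1/6})\le c\exp(-v^{3/2}/c),\qquad v>0 .
\end{equation}
Writing $u=x'-x$, we recenter along the diagonal:
\[
Z_I(x,x')=B_I(x+t,x'+t+r)-2r-u,\qquad q_I(u)=(\sqrt{r+u}-\sqrt r)^2 .
\]
For $u<-r$ the kernel is $-\infty$. The function $q_I$ is convex and comparable
to $\min(u^2/r,|u|)$, and $-q_I$ is the limit shape of $Z_I$.

Products are taken in the max-plus sense. For a kernel $H$ and functions $g,A$
with values in $[-\infty,\infty)$,
\[
gH(x')=\sup_x\,[g(x)+H(x,x')],\qquad gA=\sup_x\,[g(x)+A(x)],
\]
and $HA$, $HH'$, $gHA$ are defined likewise. We call $gH$ and $HA$
\emph{profiles}. A function is \emph{supported} where it is finite, and $g|_J$
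equals $g$ on $J$ and $-\infty$ elsewhere.

We need the Brownian version of Burke's theorem \cite{OY1}. Let $g$ be a
two-sided Brownian motion with drift $\mu>-1$, independent of $Z_I$, and let
$h=gZ_I$. Then the increments of $h$ have the same law as those of $g$, and
\begin{equation}\label{burke}
E[h(0)-g(0)]=|I|\mu^2/(1+\mu).
\end{equation}
The dual lines (input plus line minus output, for each line) are independent
Brownian motions, independent of the increments of $h$. They define a copy
$\widetilde Z$ of $Z_I$, and Pitman's inversion formula, applied line by line,
gives
\begin{equation}\label{dual}
g(z)=\inf_x\,[h(x)-\widetilde Z(z,x)].
\end{equation}
The same holds for $Z_IA$ when $A$ has drift $-\mu$.

\section{Statement of the main result}

\begin{theorem}\label{main}
Let $m=m(n)\to\infty$ with $m\le n\exp\{-(\log n)^{2/3}\}$. There are
deterministic numbers $\alpha_{n,m}\to0$ such that
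\begin{equation}\label{new}
m^{1/6}\bigg(\frac{L_{n,m}-Cn}{\sigma\sqrt n}-(2+\alpha_{n,m})\sqrt m\bigg)
\wto F_{\rm TW},
\end{equation}
with convergence of all moments. In particular, if $\chi$ has law $F_{\rm TW}$,
then for every $0<a<1$,
\[
\frac{L_{n,[n^a]}-EL_{n,[n^a]}}{\sigma n^{1/2-a/6}}\wto\chi-E\chi .
\]
For $a<3/7$ one can take $\alpha_{n,[n^a]}=0$; that is, \eqref{old} holds.
\end{theorem}

Section~\ref{SP} defines a distance between the graph and the Brownian model,
and shows that closeness at small scales gives pathwise bounds. In
Section~\ref{M1} we estimate the cost of replacing one layer, and in
Section~\ref{M2} we show that these costs can be computed in a purely Brownian
background. The centering is chosen in Section~\ref{M3}, and the resulting
cancellation is proved in Section~\ref{M4}. Section~\ref{M5} closes the
induction. The Brownian estimates are collected in Lemma~\ref{app}, whose proof
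uses nothing about the graph.

\section{Rescaled kernels and pathwise bounds}\label{SP}

Put
\[
\tau=\log n,\quad T=\tau^7,\quad K=e^{\sqrt\tau},\quad \ell=n/m,\quad
\epsilon=\tau^3\ell^{-1/2},\quad r_0=\lceil\ell^{1/10}\rceil .
\]
Then $T^c\ll K$ and $K^c\ll\ell$ for every fixed $c$. We write $o_*$ for a
quantity smaller than every power of $1/n$. An event holds \emph{w.o.p.}\ (with
overwhelming probability) if it fails with probability $o_*$. The random
quantities we estimate have moments polynomial in $n$, so such failures add
only $o_*$ to expectations.

To work \emph{in the units of $r$} is to divide horizontal distances by
$r^{2/3}$ and weights by $r^{1/3}$. An error is \emph{negligible} if it is
$O(K^c\ell^{-1/2})$ in the current units. Optimal points need only be optimal
up to such an error.

For integers $x\le y$, let $L_I[x,y]$ be the maximum length of a path in
$[x,y]\times I$. It depends only on the coins in that rectangle, and its law is
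translation invariant. The only other properties of the graph that we use are
the following two.

\begin{lemma}\label{graph}
The lines can be coupled, independently of each other, with standard Brownian
motions $\bar B^{(j)}$ so that w.o.p., for all $-n^4\le x\le y\le n^4$, all
$j\le n$ and all consecutive layers $I,I'\subset(0,n]$,
\begin{gather*}
\big|L_{I\cup I'}[x,y]-\max_{x\le z\le y}(L_I[x,z]+L_{I'}[z,y])\big|\le c\tau^2,\\
\big|L_{\{j\}}[x,y]-C(y-x)-\sigma(\bar B^{(j)}_y-\bar B^{(j)}_x)\big|\le c\tau^2 .
\end{gather*}
\end{lemma}

\begin{proof}
A path has at most one edge from $I$ to $I'$, so $L_{I\cup I'}$ exceeds the
maximum by at most $1$. Conversely, fix $x,z,y$ and choose longest paths in the
two rectangles, using only their own coins. Let $k=\lceil\tau\rceil$. If one
path has fewer than $k$ vertices, discard it. Otherwise, with probability
$1-(1-p)^{k^2}$, an edge joins one of the last $k$ vertices of the first path
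to one of the first $k$ vertices of the second. At most $2k$ is lost in either
case.

For the second bound, apply \eqref{kmt} from the first skeleton point after
$-n^4$. W.o.p.\ all skeleton gaps in the range are at most $\tau^2$, so lengths
on a line are additive up to $c\tau^2$.
\end{proof}

Given parameters $\alpha,\beta$, define, for $I=(t,t+r]$ and $u=x'-x\ge-r$,
\[
Q_I(x,x')=\frac{L_I\big[\lfloor\ell(x+t)\rfloor,\lfloor\ell(x'+t+r)\rfloor\big]
-C\ell(r+u)}{\sigma\sqrt\ell}-(2+\alpha)r-(1+\beta)u .
\]
We always have $|\alpha|,|\beta|\le\ell^{-1/5}$. The law of $Q_I$ is invariant
under horizontal shifts in $\ell^{-1}\Z$, and it is a translate of the law of
$Q_{(0,r]}$. Build $Z$ from the rescaled motions $\bar B^{(j)}$. By
Lemma~\ref{graph}, w.o.p.,
\begin{equation}\label{comp}
|Q_{I\cup I'}-Q_IQ_{I'}|\le\epsilon,\qquad
|Q_I-Z_I|\le(2\epsilon+|\alpha|)|I|+|\beta u| .
\end{equation}
Here and below, the positions $x+t$ and $x'+t+r$ lie in $[-n^2,n^2]$. By
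\eqref{LR} and a union bound over a fine grid, w.o.p.,
\begin{equation}\label{Zb}
|Z_I+q_I(u)|\le\tau^2(|I|+|u|)^{1/2}|I|^{-1/6}.
\end{equation}
Outside this range \eqref{Zb} holds with an extra logarithmic factor, so
Brownian data may be restricted to the range.

Let $D=T^{c_0+6}$, where the absolute constant $c_0$ is fixed in
Lemma~\ref{sparse}.

\begin{definition}
For deterministic $g,A$ put
\[
\delta_I(g,A;y)=P(gQ_IA\le y)-P(gZ_IA\le y),\qquad
\|\delta_I(g,A)\|=\int|\delta_I(g,A;y)|\,dy .
\]
Let $S_r$ be the supremum of $r^{-1/3}\|\delta_{(0,r]}(g,A)\|$ over all $g,A$
supported in a common interval of length $Dr^{2/3}$, and let
\[
s_r=\ell^{-1/4}+\max_{\ell^{1/20}\le r'\le r}S_{r'} .
\]
\end{definition}

The norm is the Wasserstein distance between the laws of $gQ_IA$ and $gZ_IA$.
When random profiles are substituted for $g$ and $A$, they are held fixed in
computing $\delta_I$. The term $\ell^{-1/4}$ absorbs negligible errors.

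\begin{lemma}\label{bounds}
If $s_r\le\ell^{-1/5}$, then w.o.p., for all $|I|\le2r$, both $H=Q_I$ and
$H=Z_I$ satisfy
\begin{equation}\label{AP}
|H(x,x')+q_I(u)|\le T|I|^{1/3}+q_I(u)/\tau .
\end{equation}
\end{lemma}

We first note a deterministic consequence of \eqref{AP}. Split a layer of $R$
lines into two parts which satisfy \eqref{AP}, possibly with $cT$ in place of
$T$, and let $|u|\le R/2$. Moving the intermediate point a distance $e$ from
the straight line raises the sum of the two $q$'s by at least $\min(e^2/R,e)/c$.
So, if $R\ge T^2$, any point which is optimal up to $cR^{1/3}$ satisfies
\begin{equation}\label{loc}
e\le c\sqrt T R^{2/3}+c|u|/\sqrt\tau .
\end{equation}
Since $2^{-1/3}<0.9$, this gives a \emph{bisection rule}: if the displacement
$|u|$ is at most $U$ in the units of a layer, then the displacement of an
optimal path in each half is at most $\max(0.9U,T)$ in the units of that half.

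\begin{proof}[Proof of Lemma~\ref{bounds}]
For $Z$ use \eqref{Zb}. For $Q$, call a pair $(x,x')$ \emph{near} if
$|u|\le T|I|^{2/3}$. We prove \eqref{AP} by induction on $R=|I|$, together with
the fact that its last term can be omitted for near pairs. For $R\le r_0$ both
claims follow from \eqref{comp} and \eqref{Zb}, even with $q_I/2\tau$ as the
last term. Let $R>r_0$.

\emph{Pairs that are not near.} Bisect repeatedly at optimal points. Stop at a
piece when its pair is near or it has at most $r_0$ lines. The parent $I''$ of
a final piece is not near, so $q_{I''}\ge T^2|I''|^{1/3}/c$. By convexity,
$q_{I''}$ is at most the sum of $q_{I'}$ over the final pieces $I'\subset I''$.
Each final piece has at most $c\tau$ ancestors. Hence
\[
\sum T|I'|^{1/3}\le(c\tau/T)\sum q_{I'} .
\]
The bounds for the final pieces and \eqref{comp} now give
$Q_I\le-(1-1/\tau)\sum q_{I'}\le-(1-1/\tau)q_I$. For the lower bound, make the
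same decomposition along the straight line, where $\sum q_{I'}=q_I$.

\emph{Near pairs.} Bisect into $M\asymp\tau^6$ pieces at optimal points. By the
bisection rule, all the resulting pairs are near. Call a piece \emph{bad} if,
in its own units, either $Q+q>3\tau^2$ at some near pair within distance $MT$
of $x$, or $Q+q<-3\tau^2$ at the pair on the straight line. The pairs in the
first condition are covered by $T^c$ products of intervals on which $q$ varies
by $O(1)$. By the definition of $s_r$, \eqref{Zb} and Markov's inequality, a
piece is therefore bad with probability at most
$T^cs_r+o_*\le\ell^{-1/6}$.

The pieces are independent, so w.o.p.\ at most $\tau$ of them are bad. This
holds for all $I$ and all lattice pairs simultaneously, and moving $x,x'$
within lattice cells changes $Q_I$ by $o(1)$. On the bad pieces use the
induction hypothesis. We get
\[
|Q_I+q_I|\le c(\tau^2M+\tau T)(R/M)^{1/3}\le c\tau^6R^{1/3}\le TR^{1/3}.\qedhere
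\]
\end{proof}

A \emph{hybrid} is a product of at most five kernels $Q_I$ or $Z_I$ over
consecutive layers. By convexity, hybrids satisfy \eqref{AP} with $cT$ in place
of $T$. From now on we only consider scales at which Lemma~\ref{bounds}
applies. By \eqref{loc}, optimal paths between points of an interval of length
at least $TR^{2/3}$ stay in the concentric interval of twice that length. We
tacitly restrict all profiles to such intervals.

Call a function \emph{$\rho$-regular} if $|h(x)-h(x')|\le T^2(1+|x-x'|)$ in the
units of $\rho$. When a regular profile is paired with an arbitrary one, we
keep the regular one on the larger interval. If $h$ is $\rho$-regular and $H$
is a hybrid with at most $\rho$ lines, then \eqref{AP} gives, in these units,
\begin{equation}\label{regcons}
h-cT\le hH\le h+cT^4,
\end{equation}
and optimal paths for $hH$ move at most $cT^2$ horizontally. A Brownian motion
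whose drift is at most $1$ in these units is w.o.p.\ regular.

\begin{lemma}\label{reg}
Let $H$ be a hybrid with $t$ lines, and let $g$ be supported in an interval of
length $Ut^{2/3}$, where $T\le U\le K^c$. If $\ell^{1/20}\le\rho\le t/U^7$, then
w.o.p.\ $gH$ is $\rho$-regular on the concentric interval $100$ times as long.
The same holds for $HA$.
\end{lemma}

\begin{proof}
Take an optimal path to $x$ and bisect the top piece until it has between
$\rho/2$ and $\rho$ lines. Since $0.9^7<1/2$, its displacement is then at most
$T$. By \eqref{AP}, moving its upper end by at most $1$ costs at most
$cT+cT^2/\tau\le T^2$.
\end{proof}

\section{Further estimates and comparison with Brownian directed percolation}

\subsection{Replacing one layer}\label{M1}

Fix a layer $I$ with $\rho$ lines and work in its units. Divide $\R$ into
\emph{cells} of a common length $b\in[T^3,2T^3]$, with endpoints on the lattice
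of $Q_I$. Let $h$ be regular and $A$ arbitrary, both supported in an interval
of length at most $K^c$. The case of regular $A$ and arbitrary $h$ is
symmetric.

Up to a negligible error, the profile $hQ_I$ has a finite range of dependence.
Indeed, replace $Q_I$ by a product of about $\rho^{1/3}$ kernels with at most
$\rho^{2/3}$ lines each; by \eqref{comp} this costs $c\epsilon$. In computing
the value at $x$, allow only intermediate points within $cT^2$ of $x$, and
truncate the result to the range \eqref{regcons}. W.o.p.\ these last two steps
change nothing. The same applies to $hZ_I$. For the modified profiles, cells
that are pairwise non-adjacent are independent.

Put $V=h+A$ and $v=\sup V$. A cell is \emph{active at level $y$} if
$V\ge y-T^5$ somewhere in it. A \emph{run} is a maximal interval of active
cells. For an interval $J$ of cells, let $J^+$ be $J$ with one cell added at
each end, and put
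\[
\delta_J=\delta_I(h|_{J^+},A|_J).
\]
Call $J$ \emph{isolated at level $y$} if the two added cells are inactive.

Let $p_J^Q(y)$ be the probability that the modified $hQ_I+A$ is at most $y$ on
$J$, and define $p^Z_J(y)$ likewise. Inactive cells never reach level $y$. So,
up to errors that are negligible in $L^1(dy)$,
\begin{equation}\label{prod}
\delta_I(h,A;y)=\prod_Jp^Q_J(y)-\prod_Jp^Z_J(y),\qquad p_J^Q-p_J^Z=\delta_J .
\end{equation}
The products may be taken over the runs at level $y$ or at any lower level.
They vanish for $y<v-T^2$.

Call $(h,A)$ \emph{sparse} if the cells active at level $v-T^2$ have total
length at most $D/T$. Each run at that level then satisfies
$\|\delta_J\|\le S_\rho$, so
\begin{equation}\label{cl1}
\|\delta_I(h,A)\|\le Ds_\rho .
\end{equation}
This remains true if the total length is at most $3D/T$. Using instead the runs
at level $y$, a sparse pair satisfies, up to a negligible error,
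\begin{equation}\label{cl2}
\|\delta_I(h,A)\|\le\sum_{|J|\le D/2}\int|\delta_J(y)|\,
\one(J\text{ is isolated at level }y)\,dy .
\end{equation}

\begin{lemma}\label{sparse}
Assume $s_{R-1}\le\ell^{-1/5}$. Let $g,A_0$ be supported in an interval of
length $UR^{2/3}$, where $D\le U\le K^c$. Let $I\subset(0,R]$ have $\rho$ lines,
with $K^{-c}R\le\rho\le R/(DU^7)$. Put $h=gH^-$ and $A=H^+A_0$, where $H^-$ and
$H^+$ are hybrids filling the lines below and above $I$. Suppose that on the
thicker side, after at most $\rho$ lines next to $I$, there come
$\lceil T^{c_0}\rho\rceil$ lines of a single kind, $Q$ or $Z$. Then w.o.p.\ the
profile on that side is $\rho$-regular and $(h,A)$ is sparse.
\end{lemma}

\begin{proof}
Say the thicker side is below. Write $h=h_1H_1H_2$, where $H_1$ consists of the
$\rho'=\lceil T^{c_0}\rho\rceil$ lines of one kind and $H_2$ has at most $\rho$
lines. By Lemma~\ref{reg}, $h_1$ is $\rho'$-regular, while $h_1H_1$ and $h$ are
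$\rho$-regular. By \eqref{regcons}, $|h-h_1H_1|\le cT^4\rho^{1/3}$.

Condition on $h_1$ and $A$. Let $Y_j$ be the supremum of the modified
$h_1H_1+A$ over the $j$th cell of scale $\rho'$. There are at most $K^c$ of
these variables, and those with indices of the same parity are independent.
Put $\eta=T^6\rho^{1/3}$.

Choose $c_0$ so that Lemma~\ref{app}(a), with $\Lambda=cT^3$, applies to a
shift of $3\eta$ in the units of $\rho'$. This choice does not involve $D$.
Whether $H_1$ is of kind $Z$ or $Q$, we get
\[
P(Y_j>y-\eta)\le3P(Y_j>y)+T^cs_{\rho'} .
\]
Hence $F(y)=\sum_jP(Y_j>y)$ satisfies $F(y-\eta)\le3F(y)+1$.

If $F<T$ everywhere, fewer than $T$ of the $Y_j$ are finite. Otherwise choose
$y$ with $F(y)\ge T>F(y+\eta)$, so that $F(y-\eta)\le9T+4$. By Chernoff's
bound, w.o.p.\ some $Y_j$ exceeds $y$ and at most $cT$ of them exceed $y-\eta$.
In both cases the active cells of scale $\rho$ are covered by $cT$ cells of
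scale $\rho'$ and their neighbours. Their total length is at most
$cT^{4+2c_0/3}\le D/T$.
\end{proof}

The same proof shows that $(h,A)$ is w.o.p.\ sparse when $h$ is a Brownian
motion, independent of $A$, with drift at most $2/K$. Indeed, by Burke's
theorem, $h$ is then of the form $h_1Z$ up to a constant.

Partition $(0,R]$ into layers $I_i=(t_{i-1},t_i]$. Telescoping gives, up to
negligible errors,
\begin{equation}\label{tele}
\delta_{(0,R]}(g,A_0)=\sum_iE\,\delta_{I_i}\big(gQ_{(0,t_{i-1}]},\,Z_{(t_i,R]}A_0\big).
\end{equation}
Take layers of length at most $\min(r,R/D^8)$ and comparable to it, and apply
Lemma~\ref{sparse} and \eqref{cl1}. Induction on $R$ shows that, if $r\ge r_0$
and $s_r\le T^c\ell^{-2/9}$, then
\begin{equation}\label{crude}
s_R\le T^c(R/r)^{2/3}s_r\le\ell^{-1/5},\qquad r\le R\le\min(Kr,m).
\end{equation}
Our task is to remove the factor $(R/r)^{2/3}$.

\subsection{Linearization}\label{M2}

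The distance $S_r$ concerns a single real variable. We first deduce closeness
of many variables jointly.

\begin{lemma}\label{vector}
Fix $c_1$, and let $r_0/K^3\le t\le m$ with $s_{t-1}\le\ell^{-1/5}$. In the
units of $t$, let $g,A_1,\dots,A_k$ be supported in an interval of length
$K^{c_1}$, where $k\le K^{c_1}$. Then the vectors $(gQ_{(0,t]}A_i)_{i\le k}$ and
$(gZ_{(0,t]}A_i)_{i\le k}$ are within Wasserstein distance $K^{-c_1}$ for the
supremum norm.
\end{lemma}

\begin{proof}
Convolve a $1$-Lipschitz test function with a Gaussian of standard deviation
$\eta$. This changes it by at most $k\eta$, and its partial derivatives of
order $1\le j\le4$ become $O(\eta^{1-j})$. Split $(0,t]$ into $M$ nearly equal
layers, where $M$ is a large power of $K$, and exchange them as in
\eqref{tele}.

Consider one layer, with kernel $H$, and condition on the profiles $h$ and
$A_i'$ on its two sides. Lemma~\ref{sparse} applies to each pair $(h,A_i')$. By
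\eqref{regcons}, $Y_i=hHA'_i$ is within $cT^4M^{-1/3}$ of $hA_i'$. Expand the
test function to third order around the vector $(hA_i')$. The remainder is at
most $ck^4\eta^{-3}T^{16}M^{-4/3}$.

Each moment in the expansion involves at most three of the $Y_i$. Their joint
distribution function is
\[
P(Y_{i_j}\le y_j,\ j\le3)=P(hHA'\le0),\qquad A'=\max_{j\le3}(A'_{i_j}-y_j).
\]
The active cells of $(h,A')$ lie among those of the three pairs $(h,A'_{i_j})$,
and either $h$ or $A'$ is regular. So \eqref{cl1} bounds the difference between
the two distribution functions, integrated along the diagonal direction.
Integrating over the other directions shows that the moments for $Q$ and for
$Z$ differ by at most $T^c\ell^{-1/5}$. The total error is at most
\[
2k\eta+ck^4\eta^{-3}T^{16}M^{-1/3}+MT^ck^3\eta^{-2}\ell^{-1/5}.
\]
Choose first $1/\eta$ and then $M$ to be sufficiently large powers of $K$.
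\end{proof}

\begin{lemma}\label{lin}
Let $r_0\le R\le m$ and $s_{R-1}\le\ell^{-1/5}$. Partition $(0,R]$ into at most
$2K$ layers $I_i=(t_{i-1},t_i]$ with lengths in $[R/K^2,R/D^8]$. For $g,A_0$
supported in an interval of length $DR^{2/3}$,
\[
\Big\|\delta_{(0,R]}(g,A_0)-\sum_iE\,\delta_{I_i}\big(gZ_{(0,t_{i-1}]},\,
Z_{(t_i,R]}A_0\big)\Big\|\le K^{-8}s_{R-1}R^{1/3}.
\]
The $i$th term of the sum has norm at most $2Ds_{|I_i|}|I_i|^{1/3}$.
\end{lemma}

\begin{proof}
The last claim follows from Lemma~\ref{sparse} and \eqref{cl1}. For the first,
start from \eqref{tele} and fix $i\ge2$. Let $\rho=\lceil R/K^{30}\rceil$ and
$t=t_{i-1}-\rho$.

Make the $\rho$ lines just below $I_i$ Brownian, in both probabilities that
define the $i$th term. By Lemma~\ref{sparse} and \eqref{cl1}, this costs at
most $cDs_{R-1}\rho^{1/3}$. The lower profile is now
$gQ_{(0,t]}Z_{(t,t+\rho]}$.

By Lemmas~\ref{vector} and \ref{app}(c), with $\Lambda=K^{21}$, the law of this
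profile on the relevant interval is within total variation distance $K^{-10}$
of the law of $gZ_{(0,t+\rho]}$. Under both laws, Lemma~\ref{sparse} gives
$\|\delta_{I_i}\|\le Ds_{R-1}R^{1/3}$ w.o.p. So exchanging the two laws costs
at most $cK^{-10}Ds_{R-1}R^{1/3}$. Now sum over $i$.
\end{proof}

\subsection{Centering}\label{M3}

In this subsection and the next, $r_0\le r\le m$ and $s=s_r\le\ell^{-2/9}$, and
we work in the units of $r$. Let $I$ be a layer of $r$ lines. Let $h$ and $A$
be independent Brownian motions with drifts $\mu$ and $-\mu$, where
$|\mu|\le2/K$. Put
\[
h^*=hZ_I,\qquad V^\pm=h^*\pm A .
\]
By Burke's theorem, $V^+$ and $V^-$ have independent Brownian increments with
variance parameter $2$ and drifts $0$ and $2\mu$. These are independent of the
dual lines of $I$.

Let $w_0=2D$, let $x_j$ be the center of cell $j$, and write
$\mathcal N_j=[x_j-w_0,x_j+w_0]$. If a run $J$ at level $y$ starts with cell
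$j$ and $|J|\le D/2$, put
\[
\phi_j(y)=\delta_J(y)\,\one(V^+\le y\text{ on }\mathcal N_j\setminus J).
\]
Otherwise put $\phi_j(y)=0$. For an interval $J_0$ of length at most $K^c$,
define
\[
X_j(y)=\phi_j(y)\,\one(V^+\le y\text{ on }J_0\setminus\mathcal N_j).
\]

By \eqref{dual} and the localization of optimal paths, $\phi_j$ is w.o.p.\
determined by $h^*$ and $A$ on $\mathcal N_j$ and by the dual increments within
distance $w_0$ of $x_j$. We replace $\phi_j$ by this local version, and set it
to $0$ if regularity or \eqref{regcons} fails in the window. Then $\phi_j$ is a
translate of $\phi_0$, and $\int|\phi_j|\,dy\le Ds$ for every configuration.
Moreover, $\phi_j\ne0$ forces the variables
\[
\zeta_\pm=y-V^+(x_j\pm w_0)\ge0,\qquad
\upsilon=V^-(x_j+w_0)-V^-(x_j-w_0)
\]
to be at most $T^c$ in absolute value.

Call a level \emph{interior} if no cell within $2w_0$ of an end of $J_0$ is
active. Sums over $j$ will exclude these cells and those outside $J_0$.

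\begin{lemma}\label{local}
\[
E\int_{y\ \rm interior}\Big|\delta_I(h,A|_{J_0};y)-\sum_jE(X_j(y)\mid h,A)\Big|\,dy
\le K^{-20}s .
\]
\end{lemma}

\begin{proof}
Levels below $v-T^2$ contribute negligibly to both terms. The pair is w.o.p.\
sparse, so at most $D^2$ intervals occur as runs at higher levels. Expanding
\eqref{prod} gives
\[
\sum_J\delta_J\prod_{J'\ne J}p^Z_{J'}
+O\Big(\sum_{J\ne J'}|\delta_J\delta_{J'}|\Big).
\]
The product is the conditional probability that $V^+\le y$ on $J_0\setminus J$.
So the first sum is $\sum_jE(X_j\mid h,A)$, up to a negligible error.

By Lemma~\ref{app}(a) and the monotonicity of distribution functions,
$\sup_y|\delta_J|\le s/\eta+D^c\eta+o_*$ for every $\eta>0$. Taking
$\eta=\sqrt s$ shows that the second sum has integral at most $T^cs^{3/2}$.
\end{proof}

For $\mu=0$, let $\nu$ be the image of the signed measure $\phi_0(y)\,dy\,dP$
under $(\zeta_-,\zeta_+,\upsilon)$. Its total variation is at most $Ds$, and it
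is the same for all layers of $r$ lines. The two numbers mentioned in the
introduction are
\[
\fm=\int\zeta_-\zeta_+\,d\nu,\qquad \fp=\int\zeta_-\zeta_+\upsilon\,d\nu .
\]
Both are $O(T^cs)$.

\begin{lemma}\label{center}
One can change $\alpha$ and $\beta$ by at most $T^cs$ so that, for the new
kernels,
\begin{equation}\label{small}
s_r\le T^cs,\qquad|\fm|\le T^csK^{-5},\qquad|\fp|\le T^csK^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Take $J_0=[-K^{10},K^{10}]$ and $h(0)=A(0)=0$. Put
\[
G^Q(\mu)=E\big[hQ_I(A|_{J_0})\big],\qquad G^Z(\mu)=E\big[hZ_I(A|_{J_0})\big].
\]
Then $G^Z-G^Q=E\int\delta_I\,dy$. The probability that some level above $v-T^2$
is not interior is at most $T^cK^{-5}$. On that event, both terms in
Lemma~\ref{local} have integral at most $T^cs$.

The drift multiplies $\nu$ by
$\exp(\mu\upsilon-2\mu^2w_0)=1+\mu\upsilon+O(T^c\mu^2)$. A Brownian motion with
variance parameter $2$ started at $\zeta$ stays positive for time $d$ with
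probability $\zeta(\pi d)^{-1/2}(1+O(\zeta^2/d))$. Let $d^\pm_j$ be the
distances from $\mathcal N_j$ to the ends of $J_0$. The arcsine integral gives
\[
\sum_j\frac1{\pi(d_j^-d_j^+)^{1/2}}=\frac1b+O(T^cK^{-5}).
\]
Therefore
\begin{equation}\label{calib}
G^Z(\mu)-G^Q(\mu)=b^{-1}(\fm+\mu\fp)+O\big(T^cs(\mu^2+K^{-5})\big).
\end{equation}

Subtract $\alpha'+\beta'u$ from $Q_I$, where $\alpha'=-\fm/b$ and
$\beta'=\fp/2b$. In the original units this changes $\alpha$ by
$\alpha'r^{-2/3}$ and $\beta$ by $\beta'r^{-1/3}$. It changes each $S_{r'}$,
$r'\le r$, by at most $|\alpha'|+D|\beta'|\le T^cs$.

The new value of $G^Q(\mu)$ is the old value of $G^Q(\mu+\beta')-\alpha'$. By
\eqref{burke},
\[
G^Z(\mu)=G^Z(0)+\frac{\mu^2}{1+\mu r^{-1/3}} .
\]
Together with \eqref{calib}, this shows that the new difference $G^Z-G^Q$ is
$O(T^cs(\mu^2+K^{-5}))$ for $|\mu|\le1/K$. Now apply \eqref{calib} to the new
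kernels at $\mu=0$ and $\mu=1/K$.
\end{proof}

\subsection{Cancellation for Brownian boundary data}\label{M4}

We introduce an averaged version of $S_R$. In the units of $R$, for a layer of
$R$ lines and independent standard Brownian boundary data, put
\[
N_R=\sup_{|J|\le D/2}E\int|\delta_J(y)|\,\one(J\text{ is isolated at level }y)\,dy .
\]
The integral depends only on the increments of the data on $J^+$, and it is at
most $S_R$.

\begin{lemma}\label{cancel}
If \eqref{small} holds, then $N_R\le T^cs$ for
$\ell^{1/20}\le R\le\min(Kr,m)$.
\end{lemma}

\begin{proof}
For $R\le D^8r$ use \eqref{crude}. Otherwise fix $J$ and Brownian data $g,A_0$.
The expectation to be estimated is $E\int f\delta_J\,dy$, where $f=f(g,A_0,y)$
is the sign of $\delta_J(y)$ times the indicator of isolation.

Partition $(0,R]$ into layers of $r$ lines, except for two end layers with
between $r/2$ and $r$ lines. Apply Lemma~\ref{lin} to $g|_{J^+}$ and $A_0|_J$.
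By \eqref{crude}, its error is at most $s$ in the units of $R$.

Return to the units of $r$, and put $w^*=(R/r)^{2/3}$. Consider a layer $I$ at
distance $tr$ from the nearer end, and put $\bar w=t^{2/3}$. We claim that its
term, integrated against $f$, is at most
\begin{equation}\label{goal}
T^cs/\max(\bar w,1).
\end{equation}
These bounds sum to $T^cs(R/r)^{1/3}$, which proves the lemma. Let $w_1$ be a
sufficiently large power of $T$. For $\bar w\le w_1$, the claim follows from
the last statement of Lemma~\ref{lin}. So assume $\bar w>w_1$.

\emph{Step 1: reduction to local terms.}
Let $h=gZ$ and $A=ZA_0$ be the profiles below and above $I$, computed from the
unrestricted data. Their increments are independent standard Brownian motions.
Let $J_0$ be $J$ enlarged by half a cell of scale $R$ at each end.

In the units of $R$, optimal paths from the regular data move at most $cT^2$.
Their weights exceed the local value of $g+A_0$ by at most $cT^4$. Suppose that
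$J$ is isolated at level $y$. Then no optimal path of weight above $y$ visits
the two added cells, apart from a margin of width $cT^2$ at their outer ends.
Hence, at such levels, restricting the data to $J^+$ and $J$ is w.o.p.\
equivalent to replacing $A$ by $A|_{J_0}$.

For the same reason such levels are interior, and the active cells of scale $r$
are at distance more than $4w^*$ from the ends of $J_0$. There are at most
$Dw^*$ cells $j$ at that distance. By Lemma~\ref{local}, it suffices to show
for each of them that
\begin{equation}\label{goal2}
\Big|E\int fX_j\,dy\Big|\le\frac{T^cs}{w^*\bar w}.
\end{equation}

By \eqref{dual}, the configuration is described by independent objects: $h^*$,
$A$, the dual lines of $I$, and the dual kernels $\widetilde Z^-$ and
$\widetilde Z^+$ of the lines below and above $I$. In particular,
\[
g(z)=\inf_x\,[h(x)-\widetilde Z^-(z,x)].
\]
Additive constants play no role, because $y$ is integrated against Lebesgue
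measure.

Write $x=x_j$ and $X=X_j$. Let $\mathcal F_w$ be generated by everything except
the bridges of $h^*$ and $A$ over $[x-w,x+w]$ and the dual increments that
enter $\phi_j$. Put $X_w=E(X\mid\mathcal F_w)$ for $w=w_1,2w_1,4w_1,\dots$, up
to a last value in $(\bar w/2,\bar w]$.

\emph{Step 2: the size of $X_w$.}
Let $p_d$ be the Gaussian density with variance $2d$, and let
$k_d(\zeta,z)=p_d(z-\zeta)-p_d(z+\zeta)$ be the killed heat kernel. Put
\[
w'=w-w_0,\qquad z_\pm=y-V^+(x\pm w),\qquad u=V^-(x+w)-V^-(x-w).
\]
By the Markov property, $X_w$ is the indicator that $V^+\le y$ on
$J_0\setminus(x-w,x+w)$, multiplied by
\begin{equation}\label{bridge}
\frac{\int k_{w'}(\zeta_-,z_-)\,k_{w'}(\zeta_+,z_+)\,p_{2w'}(u-\upsilon)\,d\nu}
{p_{2w}(z_+-z_-)\,p_{2w}(u)} .
\end{equation}
We may assume $z_\pm,|u|\le T\sqrt w$. The complementary event belongs to
$\mathcal F_w$ and contributes $o_*$ to $E\int|X|\,dy$. In this range,
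\begin{align*}
k_{w'}(\zeta,z)&=\frac{\zeta z}{w'}\,p_{w'}(z)\big(1+O(T^c/w)\big),\\
p_{2w'}(u-\upsilon)&=p_{2w'}(u)\Big(1+\frac{u\upsilon}{4w'}+O(T^c/w)\Big).
\end{align*}
Also $p_{2w'}(u)\le c\,p_{2w}(u)$ and
\[
\frac{p_{w'}(z_-)p_{w'}(z_+)}{p_{2w}(z_+-z_-)}\le
cw^{-1/2}e^{-(z_-+z_+)^2/8w}.
\]
Since $w\le K$, \eqref{small} and \eqref{bridge} yield
\begin{equation}\label{size}
|X_w|\le cw^{-3/2}\Big(|\fm|+\frac{T|\fp|}{\sqrt w}+\frac{T^cs}{w}\Big)
\le T^csw^{-5/2}.
\end{equation}

Let $\theta=T^c\sqrt w$ with $c$ large, let $V=h+A$, and define
\[
\mathcal E_w=\{V\le V(x)+\theta\text{ on }J_0\}.
\]
Where $X_w\ne0$, we have w.o.p.\ both $\mathcal E_w$ and $|y-V(x)|\le\theta$.
The same is true of $X$ with $w=w_1$. Thus, up to $o_*$,
\begin{equation}\label{size2}
\int|X_w|\,dy\le T^csw^{-2}\one(\mathcal E_w),\qquad
\int|X|\,dy\le Ds\,\one(\mathcal E_{w_1}).
\end{equation}
The reflection principle, applied on both sides of $x$, gives
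\begin{equation}\label{Ew}
P(\mathcal E_w)\le T^cw/w^* .
\end{equation}

\emph{Step 3: resampling rarely changes $f$.}
Resample the configuration given $\mathcal F_{2w}$, and let $f'$ be the new
value of $f$. Then
\begin{equation}\label{resample}
E\int f(X_w-X_{2w})\,dy=E\int(f-f')X_w\,dy .
\end{equation}
The same identity holds for $X-X_{w_1}$ when we resample given
$\mathcal F_{w_1}$. W.o.p.\ the profiles $h$ and $A$ change only within $4w$ of
$x$. There, their old and new values are within $\theta$ of the old values at
$x$.

Let $\mathcal G_w$ be the event that, for some $z$ and some $x'$ with
$|x'-x|\le4w$,
\[
h(x)-\widetilde Z^-(z,x')\le h(x'')-\widetilde Z^-(z,x'')+\theta
\quad\text{for all }x'' .
\]
Outside $\mathcal G_w$, the infima defining $g$ are attained away from the
window, before and after resampling. So $g$ does not change. Define
$\mathcal G_w'$ in the same way from $A$ and $\widetilde Z^+$. Then w.o.p.\
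$f=f'$ outside $\mathcal G_w\cup\mathcal G_w'$.

We next show that
\begin{equation}\label{Gw}
P(\mathcal G_w)\le T^cw/\bar w .
\end{equation}
Subtract from $h$ a trapezoid of height $3\theta$, flat on $[x-4w,x+4w]$, with
ramps of length $T^2\theta^2$. The Cameron--Martin density of this shift is
w.o.p.\ between $1/2$ and $2$. On $\mathcal G_w$, after the shift, there is
w.o.p.\ a $z$ all of whose minimizers lie in the support $\mathcal J$ of the
trapezoid. So $P(\mathcal G_w)$ is at most twice the probability that
$\mathcal J$ has this property for the unshifted $h$, plus $o_*$.

The kernel $\widetilde Z^-$ has at least $tr$ lines. Apply Lemma~\ref{app}(b)
to its reflection, with data $-h$ and $\Lambda=cT^2$. Among disjoint translates
of $\mathcal J$ inside an interval of length $\bar w$, w.o.p.\ at most $T^c$
have the property. Translation invariance now gives \eqref{Gw}, since
$|\mathcal J|\le T^cw$.

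Finally, condition on $A$ and $\widetilde Z^-$. As functions of the process
$h(\cdot)-h(x)$, the event $\mathcal E_w$ is decreasing and $\mathcal G_w$ is
increasing. This Gaussian process has nonnegative covariances, so the two
events are negatively correlated by Pitt's theorem \cite{Pitt}. Their
conditional probabilities depend on the independent objects $A$ and
$\widetilde Z^-$, respectively. Hence
\[
P(\mathcal E_w\cap\mathcal G_w)\le P(\mathcal E_w)P(\mathcal G_w)
\le\frac{T^cw^2}{w^*\bar w}.
\]
The same bound holds for $\mathcal G_w'$.

By \eqref{size2} and \eqref{resample}, each of the at most $\tau$ differences
$X-X_{w_1}$ and $X_w-X_{2w}$ contributes at most $T^cs/(w^*\bar w)$. So does
the last $X_w$, by \eqref{size2} and \eqref{Ew}. This proves \eqref{goal2}.
\end{proof}

\subsection{Return to arbitrary boundary data}\label{M5}

\begin{lemma}\label{back}
If $r_0\le R\le m$ and $s_{R-1}\le\ell^{-1/5}$, then
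\[
S_R\le e^{c\log^2\tau}\max_{\ell^{1/20}\le R'<R}N_{R'}+\tfrac12s_{R-1}.
\]
\end{lemma}

\begin{proof}
Let $M$ be a large fixed power of $T$. Apply Lemma~\ref{lin} with two end
layers of about $RM^{-1/100}$ lines, and inner layers of about $R/M$ lines. In
the units of $R$, the end layers contribute at most $cDM^{-1/300}s_{R-1}$.

For an inner layer, with $R'$ lines, both profiles are w.o.p.\ regular and the
pair is sparse. So \eqref{cl2} applies. Over all inner layers, it involves at
most $M^3$ intervals $J$.

Fix one such $J$, and let $\rho=\lceil R/\sqrt M\rceil$. By Lemma~\ref{reg},
the lower profile taken $\rho$ lines below the layer is $\rho$-regular. So, in
the units of $\rho$, only its values within $cT^2$ of $J^+$ matter. In these
units, $J^+$ has length at most $cDM^{-1/3}\le w:=M^{-1/4}$.

Apply Lemma~\ref{app}(d), with $\Lambda=cT^2$, to these $\rho$ lines, and do
the same above the layer. Outside an event of probability $2M^{-10}$, the
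increments of the two profiles on $J^+$ have a joint law bounded by
$e^{c\log^2\tau}$ times that of two independent Brownian motions. The term of
$J$ therefore has expectation at most
\[
e^{c\log^2\tau}N_{R'}+2M^{-10}s_{R-1}
\]
in the units of $R'$. Sum these bounds and take $M$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with $\alpha=\beta=0$. By \eqref{comp}, w.o.p.,
\begin{equation}\label{direct}
m^{-1/3}|Q_{(0,m]}(0,0)-Z_{(0,m]}(0,0)|\le2\epsilon m^{2/3}.
\end{equation}
For $m=[n^a]$ with $a<3/7$, the right side tends to $0$. This proves
\eqref{old} in that range. If $m\le r_0$, the right side is at most
$\ell^{-1/4}$, and we keep $\alpha=0$.

Let $m>r_0$. By \eqref{comp} we have $s_{r_0}\le2\ell^{-1/4}$. Suppose that
$r\ge r_0$ and $s_r\le\ell^{-2/9}$. Change $\alpha$ and $\beta$ as in
Lemma~\ref{center}, and let $s$ be the value of $s_r$ before the change. By
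\eqref{crude} and Lemmas~\ref{cancel} and \ref{back},
\[
S_R\le e^{c\log^2\tau}s+\tfrac12s_{R-1},\qquad r<R\le\min(Kr,m).
\]
Induction on $R$ gives $s_{\min(Kr,m)}\le e^{c\log^2\tau}s$.

At most $\sqrt\tau+1$ such steps take us from $r_0$ to $m$. Since
$\log\ell\ge\tau^{2/3}$, the accumulated factor is
\[
\exp(c\sqrt\tau\log^2\tau)=\ell^{o(1)}.
\]
Thus $s_r$, $|\alpha|$ and $|\beta|$ remain at most $\ell^{-1/4+o(1)}$
throughout, which justifies every step. In the end $S_m\le\ell^{-1/5}$. Let
$\alpha_{n,m}$ be the final value of $\alpha$.

The left side of \eqref{new} equals $m^{-1/3}Q_{(0,m]}(0,0)$, while
$m^{-1/3}Z_{(0,m]}(0,0)$ has the law of $m^{1/6}(\lambda_m-2\sqrt m)$. We have
shown that these can be coupled at mean distance at most $\ell^{-1/5}$, and
\eqref{new} follows. Both variables are w.o.p.\ at most $T$ in absolute value,
by \eqref{AP}. So their distance tends to $0$ in every $L^k$. The convergence
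of moments now follows from \eqref{LR}.
\end{proof}

\section{Rectangles with independent vertex weights}

Attach i.i.d.\ weights to the vertices of $\Z^2$. Let $L_{n,m}$ now be the
largest weight of an up-right nearest-neighbour path from $(0,1)$ to $(n,m)$.

\begin{theorem}
Suppose that the weight $\omega$ has mean $C$ and variance $\sigma^2>0$, and
that $Ee^{\theta|\omega|}<\infty$ for some $\theta>0$. Then all conclusions of
Theorem~\ref{main} hold.
\end{theorem}

\begin{proof}
For $I=(t,t+r]$, let $L_I[x,y]$ be the passage time from $(x,t+1)$ to
$(y,t+r)$. It depends only on the weights in $[x,y]\times I$, its law is
translation invariant, and its moments are polynomial in $n$. The first bound
of Lemma~\ref{graph} holds with no error. The second is the theorem of
Koml\'os, Major and Tusn\'ady \cite{KMT}. No other property of the graph was
used.
\end{proof}

\begin{remark}
In general, some correction to the centering is needed from $a=3/7$ on. For
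exponential weights of mean $1$, the correct centering is $(\sqrt n+\sqrt m)^2$.
Its term $m$ has the size of the fluctuations when $a=3/7$. For the graph, we
have not determined the corresponding coefficient of $m$.
\end{remark}

\appendix
\section{}

Let $Z=Z_{(0,\rho]}$ with $\ell^{1/30}\le\rho\le n$, and work in the units of
$\rho$. Let $T\le\Lambda\le K^{O(1)}$. All data are supported in $[0,\Lambda]$,
and all profiles are restricted to this interval. Since $Z$ is continuous, the
data may be taken upper semicontinuous. The exponents $c$ in $\Lambda^c$ below
are absolute.

\begin{lemma}\label{app}
The following hold uniformly in the data.
\begin{itemize}
\item[(a)] For $\eta>0$, we have $P(y-\eta<gZA\le y)\le\Lambda^c\eta+o_*$. If
$\eta\le\Lambda^{-c}$, then $P(gZA>y-\eta)\le3P(gZA>y)+o_*$.
\item[(b)] W.o.p.\ there is a set of at most $\Lambda^{10}+1$ points which
contains, for every $x$, a maximizer of $g(\cdot)+Z(\cdot,x)$.
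\item[(c)] Let $g,g'$ be random and independent of $Z$, and let
$K^{-O(1)}\le\eta\le1$. Suppose that, for all deterministic $A_1,\dots,A_k$
with $k=\lceil\Lambda^{10}\rceil$, the vectors $(gA_i)$ and $(g'A_i)$ are within
Wasserstein distance $\eta$. Then the laws of $gZ$ and $g'Z$ are within total
variation distance $\Lambda^c\eta^{1/4}$.
\item[(d)] Let $K^{-1}\le w\le\Lambda^{-c}$. Outside an event of probability
$w^{40}$, the increments of $gZ$ on a given interval of length $w$ have a law
bounded by $e^{c\log^2w}$ times Wiener measure.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The line ensemble.}
By \cite{OY2} and \cite[Section 4]{DOV}, there are nonintersecting Brownian
motions $W_1>\dots>W_\rho$, started at $0$, with the following property: for
all $0\le z\le x$, $B_{(0,\rho]}(z,x)$ is the last passage value across them
from $(z,\rho)$ to $(x,1)$. Put
\[
\W_i(x)=\rho^{-1/3}\big(W_i(\rho+\rho^{2/3}x)-\rho^{2/3}x\big),
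\]
and write $\W[(a,i)\to x]$ for the last passage value from $(a,i)$ to $(x,1)$.
For $-3\le a\le x$,
\begin{equation}\label{melon}
Z(z,x)=\max_i\big(b^a_i(z)+\W[(a,i)\to x]\big),
\end{equation}
where $b_i^a(z)$ is the suitably centered passage value from the source $z$ to
$(a,i)$. It is determined by the lines before time $a$, and it decreases in
$i$.

By \cite[Section 5]{DOV}, there is a copy $\widehat\W$ of $\W$, obtained from
the motions reversed at $a$, such that
\begin{equation}\label{rev}
b_1^a(z)-b^a_i(z)=\min_{a-z\le x_1\le\dots\le x_{i-1}\le a}\
\sum_{j<i}(\widehat\W_j-\widehat\W_{j+1})(x_j).
\end{equation}

We use three further facts.
\begin{itemize}
\item Given everything else, the top $k$ lines on an interval are independent
Brownian bridges, conditioned to avoid each other and line $k+1$ \cite{CH}.
\item The centered increments of each line have moments bounded by those of
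Brownian motion \cite{Wu}.
\item The GUE eigenvalues are rigid. W.o.p.\ the $i$th largest lies at distance
of order $i^{2/3}\rho^{-1/6}$ below $2\sqrt\rho$, for all $i\ge T$; see, e.g.,
\cite{Dal}.
\end{itemize}
By the last fact, \eqref{LR} and scaling, the slope of $E\W_i$ on
$[-3\Lambda,3\Lambda]$ is $O(\Lambda+i^{2/3}\rho^{-1/3})$. By the second,
w.o.p.\ all centered increments there, over a time $d$, are at most
$\tau\sqrt d+n^{-2}$.

By the Cauchy--Schwarz inequality, the increments along any monotone path
through the top $i$ lines, during a time $d\le c\Lambda$, therefore sum in
absolute value to at most
\begin{equation}\label{gain}
\tau\sqrt{id}+cd(\Lambda+i^{2/3}\rho^{-1/3})+1/n .
\end{equation}
For $i\ge\Lambda^{10}$ this is $o(i^{2/3})$. Rigidity and \eqref{rev} then give
$b_1^a-b_i^a\ge i^{2/3}/c$, and \eqref{gain} shows that this deficit cannot be
recovered. So w.o.p.\ \emph{all optimal paths are in the top
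$k_0=\lceil\Lambda^{10}\rceil$ lines from time $-3$ on}.

Part (b) follows. Fix one optimal path from $g$ to each point $(0,i)$,
$i\le k_0$, and take their starting points.

\emph{Shifting the lines.}
Let $\psi_i$ be $\theta_i$ times a fixed trapezoid of height $1$, supported in
$[-3\Lambda,3\Lambda]$, with ramps of length $d\in[K^{-O(1)},1]$. Here
$\theta_1\ge\dots\ge\theta_{k_0}\ge0$, and $\theta_i=0$ for $i>k_0$. Adding
$\psi$ preserves nonintersection. So the Gibbs property and the
Cameron--Martin formula give
\[
P(\W\in\mathcal A)\ge E\Big[\one(\W+\psi\in\mathcal A)
\exp\Big(-\sum_i\int\psi_i'\,d\W_i-\frac12\sum_i\int\psi_i'^{\,2}\Big)\Big].
\]
Put $\xi=\Lambda^c\theta_1/\sqrt d$, and suppose $\xi\le1$. By the increment
bounds, the exponent is w.o.p.\ at least $-\xi$. Hence
\begin{equation}\label{shift}
P(\W+\psi\in\mathcal A)\le e^\xi P(\W\in\mathcal A)+o_* .
\end{equation}
The heights $\theta_i$, and the event, may also depend on the lines before the
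shift begins and on independent randomness.

For (a), raise the top $k_0$ lines by $\eta$ on $[-1,\Lambda]$, with ramps of
length $1$. W.o.p.\ this raises $gZA$ by at least $\eta$. Apply \eqref{shift}.

We also need a bound on small gaps. For any set $\mathcal I\subset[1,200]$ of
indices and any $\eta\ge1/n$,
\begin{equation}\label{gaps}
P\Big(\min_{[-2\Lambda,2\Lambda]}(\W_j-\W_{j+1})\le\eta
\text{ for all }j\in\mathcal I\Big)\le(\Lambda^c\eta)^{|\mathcal I|}+o_* .
\end{equation}
Indeed, raising the top $j$ lines on this interval changes only the $j$th gap.
Do this for each $j\in\mathcal I$, by multiples of $2\eta$ up to
$\Lambda^{-c}$. The shifted events are disjoint, and \eqref{shift} applies to
each of them.

\emph{Proof of (c).}
Let $d=\sqrt\eta$ and $a\in[-2,-1]$, and put $b_i=\sup_z(g(z)+b^a_i(z))$.
Define
\[
\hat h(b,\W)(x)=\max_{i\le k_0}
\big(b_i+\W_i(a+d)-\W_i(a)+\W[(a+d,i)\to x]\big).
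\]
This is the profile obtained by forbidding jumps during $[a,a+d]$.

Every target has an optimal path that begins with one of the $k_0$ paths fixed
in the proof of (b). W.o.p.\ these initial parts make at most $k_0^2$ jumps in
total after time $-3$. Averaging over $a$, we can choose $a$ so that
$\hat h(b,\W)=gZ$ except with probability $ck_0^2d$, and so that the same holds
for $g'$ and its vector $b'$.

Condition on the lines before $a$, and apply the hypothesis with $A_i=b_i^a$.
This couples $b$ and $b'$, independently of the later increments, so that
$\max_i|b_i-b_i'|\le d$ except with probability $d$. On that event, both
sequences
\[
\theta_i=3d(k_0+1-i),\qquad\theta_i'=\theta_i+b_i-b_i'
\]
are nonnegative and decreasing. Let $\psi$ and $\psi'$ have these heights,
rising on $[a,a+d]$ and staying constant until $\Lambda$. Then
$\hat h(b,\W+\psi)=\hat h(b',\W+\psi')$. By \eqref{shift}, each shift changes
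the law by at most $\Lambda^c\sqrt d$ in total variation.

\emph{Proof of (d).}
Let the interval be $[a+w,a+2w]$, and let $k=200$. By \eqref{rev} and
\eqref{gaps}, except with probability $w^{50}$, we have
$b_1^a(z)-b_k^a(z)>\Lambda^c\sqrt w$ for every source $z$. Here we take $c$
large enough for this to exceed twice \eqref{gain} with $i=k_0$ and $d=2w$.
Then
\begin{equation}\label{few}
gZ(x)=\max_{i\le k}\big(b_i+\W[(a,i)\to x]\big),\qquad a\le x\le a+2w .
\end{equation}
Replacing $b_i$ by $\max(b_i,b_1-1)$ w.o.p.\ leaves \eqref{few} unchanged. So we
may assume $b_1-b_k\le1$.

Next we remove the conditioning on nonintersection. Put $\eta=w^{60}$ and
$\kappa^2=c\log(1/w)$. By \eqref{gaps} and chaining, the following holds except
with probability $w^{50}$.
\begin{itemize}
\item At times $a$ and $a+4w$, the gaps between the top $k+1$ lines exceed
$\eta$.
\item The increments of line $k+1$ from either end, over a time $d\le4w$, are
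at most $\kappa\sqrt{d+\eta^3}$ in absolute value.
\item The total increment of each of the top $k$ lines is at most
$\kappa\sqrt w$ in absolute value.
\end{itemize}
Free bridges with these endpoints obey the bound in the second item, with
$c\kappa$ in place of $\kappa$, with probability at least $1/2$. Add to the
$i$th bridge the function
\[
c(k+1-i)\kappa\big(\sqrt{d_*+\eta^3}-\eta^{3/2}\big),
\]
where $d_*$ is the distance to the nearer end. The shifted bridges then avoid
each other and line $k+1$. The squared Cameron--Martin norm of this shift is at
most $c\log^2w$. By the Cauchy--Schwarz inequality, the free bridges avoid each
other and line $k+1$ with probability at least $e^{-c\log^2w}$.

On the first half of the interval, the density of the free bridges with respect
to Brownian motions is at most $e^{c\kappa^2}$. So, at the cost of a factor
$e^{c\log^2w}$, we may take the lines in \eqref{few} to be independent Brownian
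motions on $[a,a+2w]$, independent of $b$.

The passage values to lines $1,\dots,k$ now form a system of Brownian motions,
each reflected off the one below. By Warren \cite{War}, its transition density
over time $w$ is a $k\times k$ determinant. The entries are derivatives and
iterated integrals, of order less than $k$, of the Gaussian kernel. Hence this
density is at most $w^{-c}$ on bounded sets.

Discard the event that some line moves by more than $1/k$ during $[a,a+2w]$.
Its probability is at most $e^{-1/(cw)}$, which is affordable despite the
factor above. The gaps between the passage values at time $a+w$ then have a law
bounded by $w^{-c}$ times that of independent exponential variables of mean
$1$. Giving the lowest line drift $1$ costs a bounded factor. The system is now
a stationary series of Brownian queues, so its top output is a Brownian motion
with drift $1$ by \cite{OY1}. Removing that drift costs another bounded factor.
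\end{proof}

\end{document}
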